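\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[paperwidth=8.5in,paperheight=11in,margin=1in]{geometry}

\newtheorem{observation}{Observation}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\T}{\mathcal{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pb}{\mathbf{b}}
\newcommand{\pc}{\mathbf{c}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}

\begin{document}

\title{Multi-way Greedy: Obvious Strategyproofness\\ beyond Two Outcomes and One Parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Obviously strategyproof (OSP) mechanisms give the right incentives even to agents who cannot reason about contingencies. Ferraioli, Penna and Ventre showed that, for single-parameter agents with two outcomes, OSP amounts to running a two-way greedy algorithm. Ferraioli and Ventre later allowed more outcomes, still for one parameter and finite domains. In this paper we characterize OSP for multi-parameter agents.

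We introduce \emph{multi-way greedy} algorithms, which raise the prices of outcomes and make irrevocable promises about them. We prove that they are exactly the OSP algorithms on every convex domain of any dimension, on every single-parameter domain, and on every domain with at most three outcomes. The equivalence does not extend to all domains: it fails for an agent with four outcomes and five types. For convex and for single-parameter domains we also give characterizations that do not mention prices.

We then apply the characterization to the sale of $m$ identical units to $n$ agents with decreasing marginal values. For real-valued types, the best welfare approximation of a deterministic OSP mechanism is $\Theta(\log\nu/\log\log\nu)$, where $\nu=\min\{m,n\}$. The known upper bound was $O(\log n)$, and it was open whether a constant is possible.
\end{abstract}

\section{Introduction}
A strategyproof (SP) mechanism makes truthful behavior optimal, but it does not ensure that the participants can see this. Li \cite{Li} formalized the difference. A mechanism is \emph{obviously strategyproof} (OSP) if, whenever an agent has to act, the worst result of acting truthfully is no worse than the best result of acting otherwise. This depends on the order in which questions are asked. An OSP mechanism therefore has an \emph{implementation tree} in addition to an algorithm and prices, and the designer must get all three right at once.

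The task is much easier when we know what such mechanisms look like. Consider agents who either win or lose and whose type is one number. Li \cite{Li} proved that, for continuous types, each of them faces an ascending or a descending price. Ferraioli, Penna and Ventre \cite{FPV} proved that, on finite domains, the OSP algorithms are the \emph{two-way greedy} ones, which treat each agent by forward greedy or by reverse greedy. Ferraioli and Ventre \cite{FV} extended this to single-parameter agents with more outcomes, again on finite domains. Their \emph{three-way greedy} format includes a condition on arbitrary paths in a graph of incentive constraints.

All of these results rely on the linear order of the types. Agents who value several items, or several units, have no such order, and the extension to them was left as a question in \cite{FPV}.

\begin{center}
\emph{Is there an algorithmic paradigm that captures OSP when types have many parameters?}
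\end{center}

\paragraph{Our contributions.}
We answer this question for quasi-linear agents with finitely many outcomes. The paradigm is easiest to describe on convex domains. Each agent sees a price for each of her outcomes. The algorithm may raise a price, or it may \emph{freeze} it, thereby promising that she will do at least as well as by buying that outcome at that price. A type \emph{covets} an outcome if, at current prices, it strictly prefers that outcome to all frozen ones. Questions obey a single rule: the types that covet an outcome must all give the same answer, and any other answer forfeits that outcome. We call such algorithms \emph{multi-way greedy}. With two outcomes, freezing ``lose'' gives reverse greedy and freezing ``win'' gives forward greedy. On non-convex domains we also allow a promise at a price other than the current one. Our main result, Theorem~\ref{thm:main}, is the following.

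\begin{center}
\begin{minipage}{0.85\textwidth}
\emph{If each agent has a convex domain, or a single parameter, or at most three outcomes, then an algorithm is OSP if and only if it is multi-way greedy.}
\end{minipage}
\end{center}

The theorem holds for each implementation tree separately, and it assumes neither individual rationality nor nonnegative prices. It covers the settings of \cite{Li,FPV,FV} described above. It also covers the usual convex domains of multi-parameter mechanism design, such as additive and submodular valuations and unrelated machines. One would like to drop the hypothesis altogether, but Theorem~\ref{thm:counter} shows that this is impossible already with four outcomes.

Section~\ref{sec:noprices} removes prices from the picture. For one parameter, OSP is equivalent to a comparison between the Riemann sums of two monotone paths (Theorem~\ref{thm:riemann}), so the arbitrary paths of \cite{FV} are not needed. On convex domains, OSP is equivalent to two-cycle monotonicity together with equations that link the connected components of the boundaries drawn by the queries (Theorem~\ref{thm:walls}).

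Section~\ref{sec:apx} gives the two tight bounds in Table~\ref{tbl}. The main one concerns multi-unit auctions with decreasing marginal values. Gkatzelis, Markakis and Roughgarden \cite{GMR} gave an $O(\log n)$-approximate OSP auction, and Ron \cite{Ron} asked whether a constant is possible; see also \cite{RS}. We improve the upper bound and prove a matching lower bound, whose proof is built on frozen outcomes. The lower bound is for the unbounded, real-valued domain, and we do not prove it for a finite grid of values. Further related work is discussed in Appendix~\ref{apx:rel}.

\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|}
\hline
Problem & Earlier bounds & This paper\\
\hline
Decreasing marginal values & $O(\log n)$ \cite{GMR} & $\Theta(\log\nu/\log\log\nu)$ (Thms.~\ref{thm:lb}, \ref{thm:ub})\\
Downward-closed set systems & $\Omega(\sqrt{\log n})$ \cite{FPV}, $O(\log n)$ \cite{CGS} & $\Omega(\log n)$ (Thm.~\ref{thm:binary})\\
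\hline
\end{tabular}
\caption{Welfare approximation of deterministic OSP mechanisms with unrestricted prices. For clock auctions, the lower bound in the second row is due to \cite{AAG}.}
\label{tbl}
\end{table}

\section{Preliminaries and Notation}
There are $n$ agents. Agent $i$ has a finite set $X_i$ of \emph{outcomes} and a private \emph{type} $v$ in a \emph{domain} $D_i\subseteq\R^{X_i}$. Her utility for outcome $a$ at price $\pi$ is $v(a)-\pi$; costs are negative values. An \emph{algorithm} $f=(f_1,\dots,f_n)$ maps each profile $\pb\in D=\prod_iD_i$ to a feasible vector of outcomes, and $p_i(\pb)\in\R$ is the price charged to $i$. The agent is \emph{single-parameter} if $X_i\subset\R$ and her types have the form $a\mapsto ta$. We then identify a type with the number $t$. Domains may be finite or infinite.

\subsection{Extensive-form Mechanisms and Obvious Strategyproofness}
We use the tree model of \cite{Mac,FPV}. Each node $u$ of an \emph{implementation tree} $\T$ carries a nonempty box $D^u=\prod_iD_i^u$, and the root carries $D$. An inner node is a \emph{query} to some agent $i$. Its children, the \emph{answers}, partition $D_i^u$ into at least two, possibly infinitely many, parts and leave the other factors unchanged. Every profile reaches a leaf after finitely many queries. The algorithm and the prices are constant on each leaf.

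Profiles $\pb$ and $\pc$ are \emph{linked} for $i$ if $b_i\ne c_i$ and the last node containing both is a query to $i$ or a leaf. The mechanism $(f,p,\T)$ is \emph{OSP} if, for every $i$ and all linked $\pb,\pc$,
\begin{equation}\label{eq:osp}
b_i(f_i(\pb))-p_i(\pb)\ \ge\ b_i(f_i(\pc))-p_i(\pc).
\end{equation}
Pairs within a leaf satisfy this with equality, and we include them only for convenience. We say that $f$ \emph{is OSP on $\T$} if such prices exist.

The prices of different agents do not interact, so we usually fix an agent $i$. We write $y,y'$ for profiles of the other agents and $Y^u$ for the set of those compatible with $u$. We also write
\[
o_{w,y}(v)=v(f_i(w,y))-p_i(w,y),\qquad U_y(v)=o_{v,y}(v).
\]
Thus \eqref{eq:osp} says that $U_y(v)\ge o_{w,y'}(v)$ whenever $(v,y)$ and $(w,y')$ are linked. Taking $y=y'$ gives $U_y=\max_wo_{w,y}$ on $D_i$. Each $o_{w,y}$ is affine and $1$-Lipschitz in the maximum norm. Hence $U_y$ is $1$-Lipschitz, and it is convex when $D_i$ is.

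\begin{observation}\label{obs:normal}
If some function $p_i:D\to\R$ satisfies \eqref{eq:osp}, then so does one that is constant on every box $D^u$ on which $f_i$ is constant.
\end{observation}
The proof is in Appendix~\ref{apx:proofs}. In particular, when constructing prices we need not check that they are constant on leaves.

\subsection{Cycle Monotonicity}
The \emph{OSP-graph} of $i$ \cite{FMPV} has an edge from $\pb$ to $\pc$, of weight $b_i(f_i(\pb))-b_i(f_i(\pc))$, whenever the two profiles are linked. Prices satisfying \eqref{eq:osp} exist if and only if no cycle has negative weight \cite{Rochet,FMPV}. This holds on infinite domains too. Indeed, in each component we can let $p_i(\pb)$ be the infimum weight of a walk from $\pb$ to a fixed vertex, which is finite because every edge has a reverse edge. For cycles of length two the condition reads
\begin{equation}\label{eq:2cmon}
(w-v)(f_i(w,y'))\ \ge\ (w-v)(f_i(v,y))\qquad\text{whenever $(v,y)$ and $(w,y')$ are linked.}
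\end{equation}
For a single-parameter agent, \eqref{eq:2cmon} says that the larger type receives an outcome at least as large.

\section{A Characterization of OSP Mechanisms}
\subsection{Setting the Scene}
\begin{definition}[Clock]
A \emph{clock} for agent $i$ on $\T$ gives each node $u$ and each $a\in X_i$ a \emph{floor} $\ell^u(a)\in[-\infty,\infty]$ and a \emph{cap} $h^u(a)\in(-\infty,\infty]$. Along any path from the root, floors never fall and caps never rise. Outcome $a$ is \emph{withdrawn} if $\ell^u(a)=\infty$. The \emph{guarantee} of type $v$ is
\[
g^u(v)=\max_{a\in X_i}\big(v(a)-h^u(a)\big),
\]
and $v$ \emph{covets} $a$ if $v(a)-\ell^u(a)>g^u(v)$. The clock is \emph{freezing} if every finite cap equals the floor of the same outcome. An outcome with a finite cap is then called \emph{frozen}, since its floor and cap can no longer move.
\end{definition}

A floor tells the agent that she will not get $a$ for less. A cap promises that she will do at least as well as by buying $a$ at that price.

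\begin{definition}[Multi-way Greedy]
Algorithm $f$ is \emph{multi-way greedy} on $\T$ if every agent $i$ has a clock that obeys the following two rules.
\begin{enumerate}[label=(G\arabic*),noitemsep]
\item If $i$ is queried at $u$ and some type in $D_i^u$ covets $a$, then all types in $D_i^u$ that covet $a$ give the same answer, and $a$ is withdrawn after every other answer.
\item If $i$ receives $a$ at a leaf $z$, then $\ell^z(a)$ is finite and $v(a)-\ell^z(a)\ge g^z(v)$ for all $v\in D_i^z$.
\end{enumerate}
\end{definition}

A \emph{favorite} of $v$ at $u$ is an outcome that maximizes $v(a)-\ell^u(a)$. The following irrevocable decision is the greedy step of the paradigm.

\begin{observation}[Clinching]\label{obs:clinch}
If a frozen outcome $a$ is the only favorite of $v\in D_i^u$, then $f_i(v,y)=a$ for all $y\in Y^u$.
\end{observation}
Indeed, by (G2) the outcome $a'$ that she receives satisfies $v(a')-\ell^u(a')\ge g^u(v)\ge v(a)-\ell^u(a)$.

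To compare with \cite{FPV}, take a single-parameter agent with $X_i=\{0,1\}$ and a freezing clock, and let $\tau=\ell^u(1)-\ell^u(0)$. While nothing is frozen, (G1) allows no query. If only $0$ is frozen, then $\tau$ rises, the types above $\tau$ stay together, and the types split off from them lose. This is reverse greedy. If only $1$ is frozen, we get forward greedy in the same way. If both are frozen, the threshold is fixed and any query is allowed. This is the \emph{revealable} case of \cite{FPV}.

\subsection{OSP is Equivalent to Multi-way Greedy}
\begin{theorem}\label{thm:main}
Suppose that every agent has a convex domain, or is single-parameter, or has at most three outcomes. Then $f$ is OSP on $\T$ if and only if it is multi-way greedy on $\T$. For agents with a convex domain or with two outcomes, the clock can be taken to be freezing.
\end{theorem}

\subsubsection{The Necessary Condition}
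Fix OSP prices as in Observation~\ref{obs:normal}, and fix an agent $i$. Say that $a$ is \emph{sold below} $u$ if $f_i(\pb)=a$ for some $\pb\in D^u$. Define
\[
\sigma^u(a)=\inf\{p_i(\pb):\pb\in D^u,\ f_i(\pb)=a\},\qquad
\eta^u(a)=\sup\{v(a)-U_y(v):(v,y)\in D^u\}.
\]
Down the tree, $\sigma$ never falls and $\eta$ never rises. Every price at which $a$ is sold below $u$ lies between $\sigma^u(a)$ and $\eta^u(a)$. We call $a$ \emph{firm} at $u$ if $\sigma^u(a)=\eta^u(a)<\infty$. We consider two candidate clocks.
\begin{itemize}[noitemsep]
\item The \emph{general candidate} has $\ell=\sigma$ and $h=\eta$.
\item The \emph{freezing candidate} has $\ell(a)=\sigma(a)$ and $h(a)=\infty$ until the first node $u$ at which $a$ is firm. From there on, $\ell(a)=h(a)=\sigma^u(a)$.
\end{itemize}
In both, an outcome $a$ that is firm at $u$ has $\ell^u(a)=h^u(a)=\sigma^u(a)$.

For a query $u$ to $i$ and a type $v\in D_i^u$, let $\delta^u(v)$ be the best result of a deviation. This is the supremum of $o_{w,y}(v)$ over all $(w,y)\in D^u$ such that $w$ answers differently from $v$. By OSP, $U_y(v)\ge\delta^u(v)$ for all $y\in Y^u$.

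\begin{lemma}\label{le:firm}
Let $u$ be a query to $i$. Outcome $a$ is firm at $u$ if it is sold below two different children of $u$, or if it is the only outcome sold below some child.
\end{lemma}
\begin{proof}
Suppose that $a$ is sold below two children. By \eqref{eq:osp}, two sales below different children have the same price. So all sales of $a$ below $u$ have one price $\pi$. Every type in $D_i^u$ can deviate to one of the two children, so $U_y(v)\ge v(a)-\pi$ on $D^u$.

Now suppose that $a$ is sold below just one child and is the only outcome there. By Observation~\ref{obs:normal} it has one price $\pi$. The types in that child have utility $v(a)-\pi$, and the other types have at least as much by \eqref{eq:osp}.
\end{proof}

\begin{lemma}\label{le:reduce}
Either candidate obeys (G1) and (G2), provided that
\begin{equation}\label{eq:key}
g^u(v)\ge\delta^u(v)\qquad\text{for every query $u$ to $i$ and every $v\in D_i^u$.}
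\end{equation}
\end{lemma}
\begin{proof}
At a leaf $z$, the floor of the allocated outcome is its price. Moreover $h^z\ge\eta^z$, so $g^z(v)\le U_y(v)$ on $D^z$. This gives (G2).

For (G1), suppose that $v$ covets $a$ at $u$. Then $a$ is neither firm nor frozen, and $\ell^u(a)=\sigma^u(a)<\infty$. By Lemma~\ref{le:firm}, $a$ is sold below exactly one child, so it is withdrawn at all the others. That child contains $v$, since otherwise $v(a)-\sigma^u(a)\le\delta^u(v)\le g^u(v)$.
\end{proof}

It remains to prove \eqref{eq:key}. OSP says that each behavior of the other agents leaves $v$ with something as good as deviating. Inequality \eqref{eq:key} says more: a single outcome, at a single price, serves as a promise to all current types and against all those behaviors. We treat the three kinds of agents in turn.

\begin{lemma}[Convex Domains]\label{le:convex}
If $D_i$ is convex, the freezing candidate satisfies \eqref{eq:key}.
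\end{lemma}
\begin{proof}
Fix a query $u$ to $i$ and let $Y=Y^u$. The set $D_i^u$ need not be convex, so we work on all of $D_i$. Partition $D_i$ into \emph{classes}: the answers at $u$, and the answers not taken at the earlier queries to $i$. If $v$ and $w$ lie in different classes, then $(v,y)$ and $(w,y')$ are linked for all $y,y'\in Y$. Until the last step of the proof, ``sold'' refers to profiles in $D_i\times Y$.

For each sold outcome $a$, let $\pi(a)$ be the infimum of its prices, and let $o_a(v)=v(a)-\pi(a)$. There are at least two classes, so \eqref{eq:osp} shows that $\pi(a)$ is finite. As in Lemma~\ref{le:firm}, an outcome sold in two classes has only one price. Therefore
\[
\Delta(v):=\sup\{o_{w,y}(v): y\in Y,\ w\text{ outside the class of }v\}
\]
is the maximum of $o_a(v)$ over the outcomes $a$ sold outside the class of $v$. By OSP, $\Delta\le U_y$ for all $y\in Y$.

Call $a$ \emph{safe} if $o_a\le U_y$ on $D_i$ for all $y\in Y$. Let $G$ be the maximum of the finitely many functions $o_a$ with $a$ safe. We show that $G\ge\Delta$.

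\emph{Step 1: walls.} Call $\theta\in D_i$ a \emph{wall point} if it is a limit of types $w_k$ outside its class. For such a point and $y,y'\in Y$,
\begin{equation}\label{eq:wall}
U_y(\theta)\ \ge\ o_{w_k,y'}(\theta)\ \ge\ U_{y'}(w_k)-\|w_k-\theta\|\ \longrightarrow\ U_{y'}(\theta).
\end{equation}
So $U_y(\theta)$ does not depend on $y\in Y$. It follows that $o_a(\theta)\le U_y(\theta)$ for every sold $a$, with equality when $a=f_i(\theta,y)$.

\emph{Step 2: away from walls, the best deviation is safe.} Suppose that $v$ is not a wall point, and let $K$ be its class. Choose $a$ sold outside $K$ with $o_a(v)=\Delta(v)$. On $K$ we have $o_a\le\Delta\le U_y$.

Now let $w\notin K$ and $y\in Y$. Let $\theta$ be the first point of the segment from $v$ to $w$ that lies in the closure of $D_i\setminus K$. Then $\theta\ne v$, and $\theta$ is a wall point. Take types $w_k\notin K$ that converge to $\theta$, and put $\phi_k=o_{w_k,y}-o_a$. The choice of $a$ gives $\phi_k(v)\le0$. Step~1 gives $\lim_k\phi_k(\theta)=U_y(\theta)-o_a(\theta)\ge0$. We have $w=\theta+\lambda(\theta-v)$ for some $\lambda\ge0$, and $\phi_k$ is affine. Hence
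\[
U_y(w)-o_a(w)\ \ge\ \phi_k(w)\ =\ (1+\lambda)\phi_k(\theta)-\lambda\phi_k(v)\ \ge\ (1+\lambda)\phi_k(\theta).
\]
Letting $k\to\infty$ shows that $a$ is safe. So $G(v)\ge\Delta(v)$.

\emph{Step 3: on walls.} Let $v$ be a wall point. Suppose first that $v$ is a limit of points $v_k$ that are not wall points. Every neighborhood of $v$ meets two classes, so we can choose $w_k\to v$ with $w_k$ outside the class of $v_k$. By Step~2, $G(v_k)\ge o_{w_k,y}(v_k)\to U_y(v)$. Since $G$ is continuous, $G(v)\ge U_y(v)\ge\Delta(v)$.

Otherwise a whole neighborhood of $v$ in $D_i$ consists of wall points. Let $a=f_i(v,y_0)$ for some $y_0\in Y$. By Step~1, for each $y\in Y$ the convex function $U_y-o_a$ vanishes at $v$ and is nonnegative near $v$. It is therefore nonnegative on $D_i$. So $a$ is safe, and $G(v)\ge U_y(v)\ge\Delta(v)$.

\emph{Step 4: back to the clock.} Let $v\in D_i^u$. We have found a safe $a$ with $o_a(v)\ge\Delta(v)\ge\delta^u(v)$. A safe outcome is only ever sold at price $\pi(a)$. If $a$ is sold below $u$, it is thus firm at $u$, and $g^u(v)\ge o_a(v)$. If not, it is sold to a type that was separated from $v$ at an earlier query $u'$. By induction on the depth, $o_a(v)\le\delta^{u'}(v)\le g^{u'}(v)\le g^u(v)$.
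\end{proof}

\begin{lemma}[One Parameter]\label{le:single}
If $i$ is single-parameter, the general candidate satisfies \eqref{eq:key}.
\end{lemma}
\begin{proof}
Let $(w,y')\in D^u$, where $w$ answers differently from $v$, and let $o=o_{w,y'}$. Assume that $w>v$; the other case follows by negating types and outcomes. Let $a=f_i(v,y_0)$ be the largest outcome that $v$ receives against any $y_0\in Y^u$. By \eqref{eq:2cmon}, $a\le f_i(w,y')$. We claim that
\[
U_y(t)\ \ge\ o(v)+(t-v)a\qquad\text{for all }(t,y)\in D^u.
\]
Recall that $U_y(v)\ge o(v)$ for all $y\in Y^u$. There are three cases.
\begin{itemize}[noitemsep]
\item If $t\le v$, use $U_y(t)\ge o_{v,y}(t)=U_y(v)+(t-v)f_i(v,y)$.
\item If $t>v$ answers as $v$ does, use $U_y(t)\ge o(t)=o(v)+(t-v)f_i(w,y')$.
\item If $t>v$ answers differently, use $U_y(t)\ge o_{v,y_0}(t)=U_{y_0}(v)+(t-v)a$.
\end{itemize}
The claim says that $\eta^u(a)\le va-o(v)$. Hence $g^u(v)\ge o(v)$.
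\end{proof}

\begin{lemma}[Few Outcomes]\label{le:few}
If $|X_i|\le3$, the general candidate satisfies \eqref{eq:key}. If $|X_i|=2$, so does the freezing candidate.
\end{lemma}
\begin{proof}
If $v$ receives a firm outcome against some $y\in Y^u$, then $g^u(v)\ge U_y(v)\ge\delta^u(v)$. If a single outcome $a$ is sold below the children not containing $v$, then $a$ is firm by Lemma~\ref{le:firm}, and $\delta^u(v)=v(a)-\sigma^u(a)\le g^u(v)$. Both arguments apply to both candidates.

Suppose that neither case holds. By Lemma~\ref{le:firm}, the outcomes that $v$ can receive are not sold below the other children, and at least two outcomes are sold there. So $|X_i|=3$, and $v$ receives the same outcome $a$ against every $y\in Y^u$. Since $U_y(t)\ge t(a)-p_i(v,y)$ for all $t$, we get $\eta^u(a)\le\sup_{y\in Y^u}p_i(v,y)$. For the general candidate this gives $g^u(v)\ge\inf_{y\in Y^u}U_y(v)\ge\delta^u(v)$.
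\end{proof}

Lemmas~\ref{le:reduce}--\ref{le:few} prove the ``only if'' part of Theorem~\ref{thm:main} and the statement about freezing.

\subsubsection{The Sufficient Condition}
This direction holds on every domain, and it completes the proof of Theorem~\ref{thm:main}.

\begin{lemma}\label{le:suff}
A multi-way greedy algorithm is OSP if each agent is charged the final floor of her outcome.
\end{lemma}
\begin{proof}
Let $i$ have type $v$ and be queried at $u$. Suppose that a false answer leads to outcome $a$ at a leaf $z'$. Then $a$ is not withdrawn after that answer, so by (G1) $v$ does not covet $a$ at $u$. For any leaf $z$ below $u$ that she can reach truthfully,
\[
v(a)-\ell^{z'}(a)\ \le\ v(a)-\ell^u(a)\ \le\ g^u(v)\ \le\ g^z(v).
\]
By (G2), her utility at $z$ is at least $g^z(v)$.
\end{proof}

\subsection{The Equivalence Fails on General Domains}
\begin{theorem}\label{thm:counter}
There is an OSP algorithm that is not multi-way greedy on any tree. It has one agent with four outcomes and five types, and one with two outcomes and two types.
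\end{theorem}
\begin{proof}
Agent 1 has outcomes $a,b,c,d$. Her types are the zero vector and the four unit vectors, split as $L=\{0,e_a,e_b\}$ and $R=\{e_c,e_d\}$. Agent 2 is single-parameter with types $y<y'$. She gets outcome $1$ if agent 1's type is in $L$, and $0$ otherwise. Types in $L$ receive $a$ against $y$ and $b$ against $y'$. Types in $R$ receive $c$ against $y$ and $d$ against $y'$. We obtain an OSP mechanism by asking agent 1 ``$L$ or $R$?'', then asking agent 2 for her type, and charging nothing.

Suppose that the algorithm is multi-way greedy on some tree, and use the prices of Lemma~\ref{le:suff}. By \eqref{eq:2cmon}, the root cannot query agent 2. It cannot separate $e_a$ from another $w\in L$, because $(e_a,y')$ and $(w,y)$ would violate \eqref{eq:2cmon}. Likewise it cannot separate $e_c$ from $e_d$. So the root asks ``$L$ or $R$?''.

Each outcome of agent 1 is sold against only one type of agent 2, so it has one price. Type $e_b$ may receive $a$ and type $e_a$ may receive $b$. By \eqref{eq:osp}, neither $a$ nor $b$ costs more than $c$ or $d$. The converse holds by symmetry, so all four prices equal some $\pi$.

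For each outcome $x$, type $e_x$ can end with utility $-\pi$. By (G2), every cap at the root is therefore at least $\pi+1$. The floor of $c$ at the root is at most $\pi$, so type $0$ covets $c$. By (G1), $c$ is withdrawn after the answer $R$. But $c$ is sold there, a contradiction.
\end{proof}

\section{Characterizations without Prices}\label{sec:noprices}
The characterization of \cite{FPV} can be stated in terms of the algorithm and the tree alone. We now give statements of this kind for our two main classes of domains.

\subsection{Single-Parameter Agents}
An \emph{ascending path} is a path in the OSP-graph along which the agent's types satisfy $t_0<\dots<t_r$. Let $x_0,\dots,x_r$ be her outcomes along it. Its \emph{lower sum} is $\sum_j(t_j-t_{j-1})x_{j-1}$, and its \emph{upper sum} is $\sum_j(t_j-t_{j-1})x_j$.

\begin{theorem}\label{thm:riemann}
A single-parameter agent has OSP prices for $(f,\T)$ if and only if, for any two ascending paths with the same first profile and the same last profile, the lower sum of one is at most the upper sum of the other.
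\end{theorem}
\begin{proof}
Go up one path and return along the other. Summation by parts shows that the weight of this closed walk is the upper sum of the first minus the lower sum of the second. The condition thus says that no \emph{unimodal} closed walk, one whose types rise and then fall, is negative. This is clearly necessary, and it implies \eqref{eq:2cmon}.

Suppose that the condition holds and that some cycle is negative. Discard all types of $i$ except the finitely many on that cycle. A \emph{gap} is a pair of consecutive remaining types, and an edge is \emph{short} if its types form a gap.

We first replace every edge by short ones. Consider an edge from $(v,y)$ to $(w,y')$, say with $v<w$, and let $u$ be the last node containing both. If $u$ is a query, let $\beta$ be the least type above $v$ that is not in the answer of $v$. If $u$ is a leaf, let $\beta$ be the successor of $v$. Let $\alpha$ be the predecessor of $\beta$. Then $(\alpha,y)$ and $(\beta,y')$ are linked, at $u$ or at an earlier query to $i$. So
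\[
(v,y),\dots,(\alpha,y),(\beta,y'),\dots,(w,y')
\]
is a path of short edges. Its outcomes are nondecreasing by \eqref{eq:2cmon}, so its weight $\sum_jt_j(x_j-x_{j+1})$ is at most $v(x_0-x_r)$, the weight of the original edge. The case $v>w$ is symmetric.

Now take a negative closed walk $C$ of short edges with as few edges as possible. The \emph{gate} of a short edge consists of its gap and the last node containing both of its ends. Suppose that two edges of $C$ cross the same gate in the same direction. Exchanging their heads gives two edges of the same total weight and splits $C$ into two shorter closed walks, one of them negative. Hence $C$ crosses each gate at most once in each direction.

Let $P$ be a subwalk of $C$ whose types lie in an interval $I$ of at least two consecutive types. We claim that $P$ crosses some gap of $I$ at most once in each direction. Let $u$ be the last node that contains $(t,y)$ for all $t\in I$ and all $y$ occurring in $P$. It is not a query to another agent, because two consecutive profiles of $P$ would then part at $u$ and would not be linked. So $u$ is a leaf, or a query to $i$ that separates the two types of some gap of $I$. All edges of $P$ across that gap (any gap, for a leaf) have the same gate. This proves the claim.

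Split $I$ at this gap and induct on $|I|$. We obtain the following for every such $P$.
\begin{itemize}[noitemsep]
\item If $P$ runs from one end of $I$ to the other, it is monotone. Indeed, it crosses the gap once, and each of the two pieces runs from one end of its subinterval to the other.
\item If $P$ starts and ends at $\min I$, it rises and then falls. Indeed, either it stays below the gap, or it consists of a rising piece, a piece above the gap that starts and ends at the least type there, and a falling piece.
\end{itemize}
Starting $C$ at its least type shows that $C$ is unimodal, a contradiction.
\end{proof}

\subsection{Convex Domains}
Fix $y,y'$. Follow a type $v$ down the tree until $y$ and $y'$ part or a leaf is reached. In the first case the \emph{class} of $v$ is the current domain of $i$, and in the second it is $\{v\}$. These classes partition $D_i$, and $(v,y)$ and $(w,y')$ are linked exactly when $v$ and $w$ lie in different classes. Let $W(y,y')$ be the set of types that are limits of types outside their class. Put
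\[
J_y(\theta,\theta')=\int_0^1(\theta'-\theta)\big(f_i(\theta+s(\theta'-\theta),y)\big)\,ds .
\]
We use two known facts about a convex domain with finitely many outcomes. If \eqref{eq:2cmon} holds for $y=y'$, then $f_i(\cdot,y)$ has SP prices, that is, prices with $U_y\ge o_{w,y}$ for all $w$ (Saks and Yu \cite{SY}). For any such prices, $U_y(\theta')-U_y(\theta)=J_y(\theta,\theta')$, since the integrand is a subgradient of $U_y$ along the segment.

\begin{theorem}\label{thm:walls}
An agent with a convex domain has OSP prices for $(f,\T)$ if and only if \eqref{eq:2cmon} holds and
\begin{equation}\label{eq:balance}
J_y(\theta,\theta')=J_{y'}(\theta,\theta')\qquad\text{for all $y,y'$ and all }\theta,\theta'\in W(y,y').
\end{equation}
Moreover, \eqref{eq:2cmon} implies \eqref{eq:balance} whenever $\theta$ and $\theta'$ lie in the same connected component of $W(y,y')$.
\end{theorem}
\begin{proof}
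For OSP prices, the computation \eqref{eq:wall} gives $U_y=U_{y'}$ on $W(y,y')$. This implies \eqref{eq:balance}.

Conversely, assume both conditions and $|D_i|\ge2$, and take SP prices for each $y$. Group the profiles $y$ by the first query to $i$ that they reach, or by their leaf if there is no such query. There are no links between different groups. In each group, choose a type $\theta_0$ that is a limit of types giving other answers to that query. It exists because $D_i$ is connected; for a leaf, any type will do. Then $\theta_0\in W(y,y')$ for all $y,y'$ in the group. Shift the prices so that $U_y(\theta_0)=0$. By \eqref{eq:balance}, $U_y=U_{y'}$ on $W(y,y')$.

Let $(v,y)$ and $(w,y')$ be linked, and put $o=o_{w,y'}$ and $v_s=v+s(w-v)$. Let $s^*$ be the infimum of those $s\in[0,1]$ for which $v_s$ is outside the class of $v$. Then $\theta=v_{s^*}$ lies in $W(y,y')$. For $s<s^*$, the profile $(v_s,y)$ is linked to $(w,y')$, so $(w-v)(f_i(v_s,y))\le(w-v)(f_i(w,y'))$ by \eqref{eq:2cmon}. Integrating gives $U_y(\theta)-U_y(v)\le o(\theta)-o(v)$. Hence
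\[
U_y(v)-o(v)\ \ge\ U_y(\theta)-o(\theta)\ =\ U_{y'}(\theta)-o(\theta)\ \ge\ 0,
\]
which is \eqref{eq:osp}.

For the last statement, assume \eqref{eq:2cmon}, take SP prices, and let $\Psi=U_y-U_{y'}$. For each $\theta\in W(y,y')$ choose $w_k\to\theta$ outside its class, with $f_i(w_k,y')$ equal to a constant $a''$. Label $\theta$ by $(a,a',a'')$, where $a=f_i(\theta,y)$ and $a'=f_i(\theta,y')$. Let $\theta$ and $\theta'$ have the same label. Against $y'$, both $a'$ and $a''$ are optimal at both points, so
\[
\Psi(\theta)-\Psi(\theta')=(\theta-\theta')(a)-(\theta-\theta')(a')=(\theta-\theta')(a)-(\theta-\theta')(a'').
\]
The profile $(\theta',y)$ is linked either to $(\theta,y')$ or to all the $(w_k,y')$. In both cases \eqref{eq:2cmon} gives $\Psi(\theta)\le\Psi(\theta')$, and equality follows by symmetry. So the continuous function $\Psi$ takes finitely many values on $W(y,y')$, and it is constant on each component.
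\end{proof}

This explains the restriction on interleaving in \cite{FPV}. On a line, cutting both the top and the bottom of the domain creates two components. With two outcomes, \eqref{eq:balance} then fixes the winning threshold.

\section{Approximation Guarantee of Multi-way Greedy Algorithms}\label{sec:apx}
The welfare of an allocation is the sum of the agents' values. A mechanism is \emph{$\rho$-approximate} if on every profile its welfare $\ALG$ is at least $\OPT/\rho$, where $\OPT$ is the maximum welfare.

\subsection{Multi-unit Auctions with Decreasing Marginal Values}
There are $m$ identical units and $n\ge2$ agents, and $X_i=\{0,\dots,m\}$. Let $\nu=\min\{m,n\}$. A type has $v(0)=0$, and its \emph{marginals} $v_q=v(q)-v(q-1)$ satisfy
\[
v_1\ge v_2\ge\dots\ge v_m\ge0,\qquad v_1\ge1.
\]
This domain is convex. The condition $v_1\ge1$ gives an ascending auction a scale to start from. The lower bound also holds without it, by restriction.

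\begin{theorem}\label{thm:lb}
If an OSP mechanism is $\rho$-approximate for an integer $\rho$, then $\nu<(8\rho)^{6\rho+2}$. Hence $\rho=\Omega(\log\nu/\log\log\nu)$, whatever prices the mechanism uses.
\end{theorem}
\begin{proof}
By Theorem~\ref{thm:main}, every agent has a freezing clock. Let $r=8\rho$, and suppose that $\nu\ge r^{R+1}$ with $R=6\rho+1$. We walk down the tree in $R$ rounds. Each round will irrevocably commit at least $m/(6\rho)$ further units, which is a contradiction.

Each agent is \emph{active} or \emph{retired}. A retired agent has a fixed type and answers according to it. We maintain the following invariant: for some $M\ge1$, the current domain of every active agent contains all types whose marginals are all at least $M$. Initially $r^{R+1}$ agents are active, and the others are retired with arbitrary types. A round that starts with $k$ active agents ends when $k/r$ remain. So at least $r$ agents are always active.

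\emph{The types used in a round.} Let $M$ and $k$ be the values at the start of the round, and let $d=\lfloor m/k\rfloor\ge m/(2k)$. Choose $\lambda$ so large that
\begin{equation}\label{eq:lambda}
(M+2)m+\sum_{j\text{ already retired}}b_j(m)\ \le\ \lambda m/r,
\end{equation}
where $b_j$ is the type of $j$. For $s\ge0$, let $v^s$ have marginals $M+1+s+\lambda$ on the first $d$ units and $M+1+s$ on the rest. Let $\Gamma=\{v^s:s\ge0\}$. For every active agent, each point of $\Gamma$ has a neighborhood in $D_i$ that lies in her current domain. We keep this true throughout the round.

\emph{Answering a query.} Suppose that an active agent $i$ is queried. None of her floors is $-\infty$, since all types would covet that outcome and give the same answer. There are two cases.

\begin{description}
\item[Every type on $\Gamma$ covets some outcome.] Coveting a given outcome is an open condition. By (G1), the answer is constant on a neighborhood of each point of $\Gamma$. Since $\Gamma$ is connected, all these answers agree, and we give this answer.

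To check the invariant, let $q$ be the largest outcome that is not withdrawn. It is the only favorite of every type whose marginals are all large enough. It is not frozen, because otherwise $v^s$ would covet nothing for large $s$. So all such types covet $q$ and give the same answer as $\Gamma$. The invariant persists with a larger constant.

\item[Some $v^s$ covets nothing.] Then a frozen outcome $Q$ is a favorite of $v^s$. Raise the first $Q$ marginals of $v^s$ by $\varepsilon$ and lower the others by $\varepsilon$. For small $\varepsilon\in(0,1)$, the new type lies in her current domain and has $Q$ as its only favorite. We retire $i$ with this type and record $s_i=s$ and $Q_i=Q$. By Observation~\ref{obs:clinch}, she receives exactly $Q_i$ units, whatever the others do from now on.
\end{description}

\emph{The round ends.} Between two retirements the walk follows a single profile, in which all active agents have type $v^0$. So it reaches another retirement or a leaf after finitely many steps. At a leaf, some active agent would receive at most $m/r$ units. By the invariant, we could give her an additive type with arbitrarily large marginals, keeping the other types fixed. The ratio $\OPT/\ALG$ would then exceed $\rho$. So no leaf is reached.

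\emph{The round commits many units.} Let $B$ be the sum of the $Q_i$, and $s$ the largest $s_i$, over the agents retired in this round. Consider the profile in which the $k/r$ agents that are still active have type $v^0$. By \eqref{eq:lambda},
\[
\ALG\ \le\ \frac{\lambda m}{r}+(\lambda+s)B+\frac kr\,\lambda d\ \le\ (\lambda+s)B+\frac{2\lambda m}{r}.
\]
Giving $d$ units to each of the $k$ agents of this round shows that $\OPT\ge\lambda m/2$. Giving everything to an agent with $s_i=s$ shows that $\OPT\ge sm$. Therefore
\[
\frac1\rho\ \le\ \frac{\ALG}{\OPT}\ \le\ \frac{3B}{m}+\frac4r ,
\]
and so $B\ge m/(6\rho)$. After $R$ rounds, more than $m$ units are committed.
\end{proof}

The matching algorithm is a clock auction with several levels of service, in the style of \cite{GMR}. Holdings grow by a factor of about $r$ in each of about $r$ phases.

\begin{theorem}\label{thm:ub}
There is an $O(\log\nu/\log\log\nu)$-approximate OSP mechanism. Its prices and the agents' utilities are nonnegative.
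\end{theorem}
\begin{proof}
Let $r\ge2$ be the least integer with $r^r\ge2\nu$. Put
\[
B=\max\{1,\lfloor m/(r+1)\rfloor\},\qquad q_0=\max\{1,\lfloor B/n\rfloor\}.
\]
Then $m/B\le2(r+1)$ and $B/q_0\le2\nu$. If $B=1$, let $L=0$. Otherwise $q_0\le B/2$. In that case, set $q_{j+1}=rq_j$ as long as $B/q_j>2r$, and then end the sequence with $q_L=B$. We get $L\le r$ and $2\le q_j/q_{j-1}\le2r$ for $1\le j\le L$. Let $q_{-1}=0$ and $k_j=\lfloor B/q_j\rfloor$.

\emph{The mechanism.} Each agent has a personal price per unit, initially $1/(2m)$. Phase $j=0,\dots,L$ runs as follows.
\begin{enumerate}[noitemsep]
\item Each remaining agent is asked whether extending her holding from $q_{j-1}$ to $q_j$ units is worth at least its cost at her price.
\item While more than $k_j$ agents remain, one with the lowest price has that price doubled and is asked again.
\item The remaining agents buy the extension at their prices.
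\end{enumerate}
An agent who says no leaves with $q_{j-1}$ units. Every play is finite. At most $\sum_jk_jq_j\le(L+1)B\le m$ units are sold.

\emph{Incentives.} Freeze each holding, when it is reached, at the total paid so far. Give each larger $q_l$ the floor equal to that total plus the cost of the additional units at her current price. Withdraw all other outcomes, and withdraw the larger $q_l$ when she leaves. By concavity, a type that covets a larger holding accepts the next extension, so (G1) holds. No accepted extension lowers her utility, so (G2) holds and utilities are nonnegative. By Lemma~\ref{le:suff}, the mechanism is OSP.

\emph{Welfare.} Let $\mu_j$ be the highest price produced by a doubling in phase $j$, or $0$ if there is none. If $\mu_j>0$, exactly $k_j$ agents buy in that phase. Each buys at least $q_j/2$ units at a price of at least $\mu_j/2$ per unit. The phase thus adds at least $k_jq_j\mu_j/4\ge\mu_jB/8$ to the welfare. Hence $\sum_j\mu_j\le8\ALG/B$, and no price exceeds $\mu^*=1/(2m)+8\ALG/B$.

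If an agent leaves at price $\mu$ in phase $j$, concavity gives
\[
v(x)\ \le\ v(q_{j-1})+\mu q_j+\mu^*x\qquad\text{for all }x.
\]
We bound the middle terms in three cases.
\begin{itemize}[noitemsep]
\item In phase $0$ nobody refuses the initial price, and doublings occur only if $q_0=1$. Then $v(x)\le\mu^*x$, so the middle term is not needed.
\item An agent who leaves in step 1 of a later phase paid $\mu$ per unit for her previous extension. So $v(q_{j-1})\ge\mu q_{j-1}$ and $\mu q_j\le2r\,v(q_{j-1})$. These terms total at most $2r\ALG$.
\item The agents who leave in step 2 of a phase $j\ge1$ contribute at most $k_{j-1}q_j\mu_j\le2rB\mu_j$. These terms total at most $16r\ALG$.
\end{itemize}
At most one agent never leaves, and she has $v(m)\le(m/B)v(B)$. Summing over an optimal allocation gives
\[
\OPT\ \le\ (1+18r+m/B)\ALG+m\mu^*\ \le\ (36r+19)\ALG+\tfrac12 .
\]
Since $\OPT\ge1$, the ratio is at most $72r+38=O(\log\nu/\log\log\nu)$.
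\end{proof}

\subsection{Downward-Closed Set Systems}
We finally return to the binary single-parameter problems of \cite{FPV}, where the feasible sets of winners are closed under taking subsets. An $O(\log n)$-approximate clock auction is known \cite{CGS}. Afshinmehr et al.\ \cite{AAG} showed that it is asymptotically optimal among deterministic clock auctions, using two disjoint groups of equal size. We observe that this set system is hard for all two-way greedy algorithms, including those that pay the agents. This improves the $\Omega(\sqrt{\log n})$ bound of \cite{FPV} to the right order.

\begin{theorem}\label{thm:binary}
Split $n=2k$ agents into two groups of size $k$, and let a set be feasible if it lies within one group. With values in $\{1/k,\dots,1/2,1\}$, every OSP mechanism has approximation ratio at least $\frac12\sum_{j\le k}1/j$.
\end{theorem}
\begin{proof}
We walk down the tree with all agents initially \emph{alive}. If a group has $j$ alive agents, each of them keeps the \emph{candidates} $1/j,\dots,1$ in her current domain. A dead agent has a fixed value, answers according to it, and never wins. An alive agent whose candidates all give the same answer gives that answer.

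Suppose that a query separates two candidates $\alpha<\beta$ of an agent. By \eqref{eq:2cmon}, either $\alpha$ never wins below this node or $\beta$ always wins. In the first case the agent dies with value $\alpha\ge1/j$, and we continue. In the second case we stop and let $A$ be her group. If we reach a leaf instead, let $A$ be a group containing all the winners.

Let $j$ be the number of alive agents in $A$. Give each of them value $1/j$, except that the agent at whom we stopped gets $\beta$. Give the alive agents of the other group value $1$. Only alive agents of $A$ win, so $\ALG\le2$. The values in the other group are at least $1/k,1/(k-1),\dots,1$ in a suitable order, so $\OPT\ge\sum_{j\le k}1/j$.
\end{proof}

\section{Conclusions}
The link between OSP and greedy algorithms does not depend on having two outcomes or one parameter. On convex domains, a deviation is always ruled out by one frozen outcome, and this is enough structure to determine the approximation ratio of a multi-parameter problem.

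Several questions remain. Theorem~\ref{thm:counter} rules out multi-way greedy as a description of OSP on all finite domains, but an approximate form of Lemma~\ref{le:convex} may hold on fine grids. That would be a first step towards a version of Theorem~\ref{thm:lb} for bounded integer values. We have also assumed finitely many outcomes and finite plays, which leaves out divisible goods and continuous-time clocks.

\appendix

\section{Postponed Proofs}\label{apx:proofs}
\begin{proof}[Proof of Observation~\ref{obs:normal}]
The highest nodes $u$ at which $f_i$ is constant on $D^u$ partition $D$. A profile outside such a box is linked to all of its profiles or to none. If no outside profile is linked to the box, set $p_i=0$ on it. Otherwise replace $p_i$ on the box by its infimum there, which is finite by \eqref{eq:osp}.

Inside a box, \eqref{eq:osp} now holds with equality. Between two linked boxes, the left side of \eqref{eq:osp} has not decreased. The right side is the supremum of values that the left side already bounded.
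\end{proof}

\section{Further Related Work}\label{apx:rel}
Milgrom and Segal \cite{MS} related clock auctions to reverse greedy algorithms. The idea of clinching comes from Ausubel \cite{Aus}. Pycia and Troyan \cite{PT} describe OSP in environments without transfers through \emph{millipede} games, in which an agent either clinches an outcome or passes. Frozen outcomes play a similar role here, as do the fixed ``quitting'' transfers in Li's personal-clock auctions \cite{Li}. In our setting a query may leave several answers with an undetermined outcome.

For multi-parameter agents with transfers, earlier results concern particular problems. Bade and Gonczarowski \cite{BG} study two goods with additive values, and de Keijzer, Kyropoulou and Ventre \cite{KKV} study single-minded bidders. Ron \cite{Ron} proves tight lower bounds for additive, unit-demand and unknown single-minded bidders. Ron and Schoepflin \cite{RS} show that randomization gives constant ratios in these settings (multi-unit, for single-minded bidders) and for decreasing marginal values. Together with Theorem~\ref{thm:lb}, this separates randomized from deterministic mechanisms in the last case. Valenzuela-Stookey \cite{VS} characterizes OSP within a class of one-shot trading mechanisms for multi-dimensional task allocation.

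For downward-closed set systems, \cite{AAG} also proves an $\Omega(\log n/\log\log n)$ lower bound for randomized OSP mechanisms that are individually rational and never pay the agents. Theorem~\ref{thm:binary} is limited to deterministic mechanisms but makes neither assumption.

\end{document}
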